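\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\rmk}{\noindent{\textbf{Remark}:}}
\newcommand{\ntt}{\noindent{\textbf{Notation}:}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\mca}[1]{{\mathcal{#1}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}

\title{Topological infinite transitivity on Jacobian Kummer surfaces
and other $K3$ surfaces\thanks{2020 Mathematics Subject Classification, 14J28, 14J50, 37F80}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the orbit closures and the invariant measures of a large automorphism group of a
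$K3$ or Enriques surface, acting on $n$-tuples of points for arbitrary $n$. The group is
required to contain translations of infinite order along two elliptic fibrations. Torus
quotients and points on periodic curves are excluded. As an application, if $X$ is a sufficiently
general Jacobian Kummer surface, then any $n$ distinct points can be moved by an automorphism
arbitrarily close to any $n$ given points. Thus every map from $X$ to itself is a pointwise
limit of automorphisms.
\end{abstract}

\section{Introduction}

A complex projective $K3$ surface $X$ has no nonzero vector fields, and $\Aut(X)$ is a finitely
generated discrete group \cite{sterk}. The Torelli theorem describes this group through its
action on cohomology. It says little about how the group moves the points of $X$.

The classical example is the {\em Jacobian Kummer surface} of a curve $C$ of genus $2$, the
minimal resolution of $J(C)/\{\pm1\}$. When its Picard number is $17$, Kondo \cite{kondo} found
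generators of the automorphism group, following work of Keum \cite{keum}. Ohashi \cite{ohashi}
replaced them by involutions and showed that the free involutions fall into $31$ conjugacy
classes. Our first theorem says that this group is as close to being infinitely transitive as a
countable group can be. Let $\vol$ be the probability measure on $X$ defined by the holomorphic
$2$-form.

\begin{thm}\label{thm1}
Let $X$ be the Jacobian Kummer surface of $C$, and let $P\subset X$ be the set of points with
finite $\Aut(X)$-orbit. Assume that the six branch points of $C\to\bb{P}^1$ do not lie on a
circle.
\begin{enumerate}
\item The set $P$ is finite. For every $n$, the orbit of every $n$-tuple of distinct points of
$X\setminus P$ is dense in $X^n$ in the classical topology.
\item The only invariant probability measure on the set of these tuples is $\vol^{\otimes n}$.
\item If the cross ratios of the branch points generate a field of transcendence degree $3$
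over $\bb{Q}$, then $P$ is empty.
\end{enumerate}
\end{thm}

In case (3), $\Aut(X)$ is therefore dense in the set of {\em all} maps $X\to X$ for the topology
of pointwise convergence. For instance, any finitely many nonempty open sets are met by a single
smooth rational curve. Also, given nonempty open sets $O_1,O_1',\dots,O_n,O_n'$, each of
Ohashi's $31$ classes contains an involution $\sigma$ with $\sigma(O_i)\cap O_i'\neq\emptyset$
for all $i$.

Theorem \ref{thm1} comes from a general classification. An automorphism of infinite order is a
{\em twist} along an elliptic fibration if it acts on every smooth fiber by a translation. The
fibration need not have a section. For an action of a group, a point or an irreducible curve is
{\em periodic} if its orbit is finite.

\begin{dfn}\label{df}
Fix a countable group $\Gamma$ and two elements $h,h'\in\Gamma$. A {\em $\Gamma$-surface} is a
projective $K3$ surface $X$ with an action of $\Gamma$ by automorphisms such that
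\begin{itemize}
\item $h$ and $h'$ act as twists along different fibrations, and
\item the complement $U$ of the periodic curves is simply connected.
\end{itemize}
A {\em link} between two $\Gamma$-surfaces is a holomorphic or antiholomorphic isomorphism which
is equivariant under a subgroup of finite index.
\end{dfn}

The second condition is automatic if there are no periodic curves, and Corollary \ref{cor1} deals
with the case where it fails. We will see that there are only finitely many links between two
given $\Gamma$-surfaces.

Let $X_1,\dots,X_n$ be $\Gamma$-surfaces, not necessarily distinct. For
$z\in U_1\times\dots\times U_n$, consider all equations of the forms
\begin{equation}\label{eqs}
x_i=p\quad(p\text{ a periodic point}),\qquad x_j=c(x_i)\quad(c:X_i\to X_j\text{ a link})
\end{equation}
which $z$ satisfies, where $i=j$ is allowed. Let $M_z$ be the connected component through $z$ of
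their solution set in $\prod U_i$. We call it a {\em special submanifold}. It is isomorphic to a
product of some of the $U_i$ and of components of real loci, and the holomorphic $2$-forms define
a finite measure on it (Section \ref{tori}).

\begin{thm}\label{thm2}
Let $\Gamma$ act diagonally on $U_1\times\dots\times U_n$.
\begin{enumerate}
\item For every $z$, the closure of $\Gamma z$ is the union of the finitely many translates of
$M_z$.
\item Every finite invariant Borel measure is a countable sum of multiples of the natural
measures of special submanifolds. An ergodic one is carried by the translates of a single special
submanifold.
\end{enumerate}
\end{thm}

So the obvious relations (\ref{eqs}) are the only constraints on an orbit. The statement has the
form of Ratner's theorems \cite{ratner}, although a $K3$ surface is not homogeneous.

\begin{cor}\label{cor1}
Let $S$ be a projective $K3$ surface or an Enriques surface, and let $G\subset\Aut(S)$ contain
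twists along two different fibrations. Let $S^\circ$ be the complement of the periodic curves.
Assume that the surface obtained by contracting them has no finite cover by a torus which is
\'etale in codimension one. Then for every $n$ the orbit closures and the finite invariant
measures on $(S^\circ)^n$ are the images, under a finite covering, of those described in
Theorem \ref{thm2}.
\end{cor}

\begin{cor}\label{cor2}
A measurable, volume preserving, $\Gamma$-equivariant map between two $\Gamma$-surfaces agrees
almost everywhere with a holomorphic or antiholomorphic isomorphism.
\end{cor}

The case $n=1$ has been studied in depth. Cantat \cite{cantat} introduced the use of twists for
this problem. Cantat and Dujardin \cite[Theorems A and E]{cd-inv} showed that a Zariski diffuse
ergodic measure is absolutely continuous either on the surface or on a totally real analytic
surface, and they described the orbit closures when there is no invariant algebraic subset. See
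also \cite{cd-hyp}. They proved the finiteness of $P$ that we use \cite[Theorem C]{cd-fin}, and
the absence of finite orbits on very general Wehler surfaces \cite[Theorem A]{cd-fin}. From
\cite{cantat,cd-inv} we borrow the idea of testing an analytic germ against the invariant tori of
twists.

For $n\ge2$ there is a new difficulty. A twist moves all $n$ points at once, and an orbit could
be trapped in the dense union of hypersurfaces where their rotation vectors are rationally
dependent. The stiffness theorem of \cite{befr} does not apply either. It assumes expansion on
all proper exterior powers of the tangent bundle, whereas the volume along each factor of $X^n$
is preserved. I know of no earlier classification for $n\ge2$. Groups without twists and
stationary measures are not treated here.

The proof goes as follows. Section \ref{twists} collects the properties of twists. In Section
\ref{alg} we show that links account for all algebraic relations along an orbit, even when
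tangent directions are taken into account. Hence the fiber directions of the conjugates of $h$
at the $n$ points are algebraically independent. In Section \ref{tori} we deduce by linear
algebra that a submanifold tangent to the invariant tori of all these conjugates is open. This
one statement gives both parts of Theorem \ref{thm2} in Section \ref{proofs}. Sections
\ref{kummer} and \ref{periodic} contain the computations on Jacobian Kummer surfaces.

\medskip
{\ntt} Topological terms refer to the classical topology unless we say ``Zariski''. A
{\em submanifold} is connected, locally closed and real analytic. For a twist $k$ we write $f_k$
for its fibration, $F_k$ for the class of a fiber and $L_k(x)=\ker(df_k)_x$ for the fiber
direction at a point of a smooth fiber. The surface $X$ with the opposite complex structure is
$X^c$. If $X$ is a $\Gamma$-surface, so is $X^c$. We often replace $\Gamma$ by a subgroup of
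finite index and $h,h'$ by powers. This changes neither the periodic points and curves nor the
links.

\section{Twists}\label{twists}

Let $k$ be a twist on a $K3$ surface $X$. Each nontrivial power of $k$ fixes only finitely many
fibers pointwise. So $k$ has infinite order on all but countably many smooth fibers.

\begin{lem}\label{degree}
If a divisor $D$ satisfies $k^*D\sim D$, then $D\cdot F_k=0$.
\end{lem}
\begin{proof}
A line bundle on an elliptic curve which is invariant under a translation of infinite order has
degree $0$.
\end{proof}

Over a small disc $\Delta$ of regular values, write
$f_k^{-1}(\Delta)=(\Delta\times\bb{C})/(\bb{Z}+\bb{Z}\tau(t))$. The basis $1,\tau(t)$ identifies
this real analytically with $\Delta\times\bb{R}^2/\bb{Z}^2$. In these {\em Betti coordinates}
\[k(t,y)=(t,y+\beta(t)),\]
where $\beta=(\beta_1,\beta_2):\Delta\to\bb{R}^2$ is real analytic. The next lemma is well known,
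cf.\ \cite[Section 3]{cd-inv}.

\begin{lem}\label{betti}
The map $\beta$ is nonconstant on every real analytic arc, and it has rank $2$ on a dense open
set.
\end{lem}
\begin{proof}
The function $\zeta=\beta_1+\beta_2\tau$ is holomorphic. Suppose $\beta=b$ on an arc. Then
$\zeta=b_1+b_2\tau$ on $\Delta$. By analytic continuation, $b$ is an element of
$\bb{R}^2/\bb{Z}^2$ which is fixed by the monodromy, and it has infinite order. The fixed
subgroup then has positive dimension, so $H^1$ of a fiber has a nonzero invariant class. Since
$H^1(X,\bb{R})=0$, this contradicts the invariant cycle theorem.

Finally, $d\beta_1+\tau\,d\beta_2=(\zeta'-\beta_2\tau')\,dt$ shows that the rank of $\beta$ is
everywhere $0$ or $2$.
\end{proof}

From now on $X$ is a $\Gamma$-surface.

\begin{lem}\label{per}
\begin{enumerate}
\item There are finitely many periodic curves. They lie in singular fibers of every twist in
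$\Gamma$, and no fiber of $f_h$ consists only of periodic curves.
\item The periodic points in $U$ form a countable set.
\item For each $x\in X$, the $h$-periodic points in the orbit $\Gamma x$ lie in a proper Zariski
closed subset of $X$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By Lemma \ref{degree}, a periodic curve is orthogonal to the fiber class of every twist. In
particular it is orthogonal to $F_h+F_{h'}$, which has positive square. So it has negative square
and is a component of a reducible fiber. The last assertion follows from $F_h\cdot F_{h'}>0$.

(2) The generically finite map $\phi=(f_h,f_{h'})$ sends the periodic points into a countable
set. So it remains to consider the finitely many curves $D$ contracted by $\phi$. If $D$ is not
periodic, some translate of $D$ is not contracted. Hence $D$ contains only countably many
periodic points.

(3) Since $\Aut(X)$ is finitely generated, there is a finitely generated ring $A\subset\bb{C}$
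over which $x$, a proper model of $X$ and all automorphisms are defined. By \cite{cassels}, $A$
embeds in $\bb{Z}_p$ for some $p$. For an endomorphism of a proper $\bb{Z}_p$-scheme, the
periods of the periodic $\bb{Z}_p$-points are bounded \cite[Theorem 2]{fakhruddin}. So the points
in question lie in $\Fix(h^N)$ for some $N>0$.
\end{proof}

\begin{lem}\label{links}
There are finitely many links between two $\Gamma$-surfaces. If $x\in U$ is not periodic, the
group of links $X\to X$ fixing $x$ is trivial or generated by an antiholomorphic involution.
\end{lem}
\begin{proof}
A link $X\to X$ commutes with powers of $h$ and $h'$. A very general fiber is the closure of an
orbit of such a power. So the link permutes the fibers of $f_h$, and also those of $f_{h'}$. The
automorphisms fixing the class $F_h+F_{h'}$ of positive square form a finite group. As links can
be composed and inverted, the first assertion follows.

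The fixed locus of a nontrivial holomorphic link is a proper algebraic subset invariant under a
subgroup of finite index. It consists of periodic curves and periodic points, so it does not
contain $x$.
\end{proof}

\section{Invariant subvarieties}\label{alg}

In this section $Y=X_1\times\dots\times X_m$ is a product of $\Gamma$-surfaces, and $\omega_i$ is
a nonzero holomorphic $2$-form on $X_i$.

\begin{lem}\label{div}
An invariant hypersurface of $Y$ is disjoint from $\prod U_i$.
\end{lem}
\begin{proof}
Passing to finite index, we may assume that the hypersurface $D$ is irreducible. Its class is
$\sum D_i$ in $\Pic(Y)=\bigoplus\Pic(X_i)$, and each $D_i$ is invariant. Choose $i$ with
$D_i\neq0$. By Lemma \ref{degree}, $D_i$ is orthogonal to $F_h$ and $F_{h'}$. Only finitely many
irreducible curves of $X_i$ are orthogonal to both, and $D$ meets a general slice
$X_i\times\{y\}$ in such curves. Hence $D$ is the inverse image of one of them, and this curve is
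periodic.
\end{proof}

\begin{prop}\label{zar}
Let $z_i\in U_i$ be nonperiodic points. Assume that there is no holomorphic link $c$ with
$c(z_i)=z_j$ and $i\neq j$. Then the orbit of $z=(z_1,\dots,z_m)$ is Zariski dense in $Y$.
\end{prop}
\begin{proof}
We use induction on $m$, the case $m=1$ being clear. Replace $\Gamma$ by a subgroup of finite
index for which the Zariski closure $Z$ of $\Gamma z$ is minimal. Then $Z$ is irreducible. By
induction it dominates the product of any $m-1$ factors, and by Lemma \ref{div} it is not a
hypersurface. So if $Z\neq Y$, then $Z\to Y'=\prod_{i<m}X_i$ is generically finite.

Consider the normalization of $Y'$ in the function field of $Z$. By purity its branch locus is
empty or a hypersurface, and it is invariant. By Lemma \ref{div} the covering is unramified over
the simply connected set $\prod_{i<m}U_i$, so it has degree one. Thus $Z$ is the graph of a
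dominant rational map $\varphi:Y'\dashrightarrow X_m$.

Write $\varphi^*\omega_m=\sum_{i<m}c_i\omega_i$. This form is nonzero and its square is zero, so
exactly one $c_i$ is nonzero. At a general point the kernel of $d\varphi$ is the kernel of this
form. Hence $\varphi$ factors through $X_i$, and $Z$ does not dominate $X_i\times X_m$. It
follows that $m=2$. By symmetry $\varphi$ is birational, hence an isomorphism of $K3$ surfaces.
It is a link with $\varphi(z_1)=z_2$, contrary to the assumption.
\end{proof}

Next we take tangent directions into account. Let $\mca{P}$ be the variety of pairs $(y,q)$,
where $y\in Y$ and $q=(q_i)$ is a tuple of projective isomorphisms
$q_i:\bb{P}(T_{z_i}X_i)\to\bb{P}(T_{y_i}X_i)$. It is a principal bundle over $Y$ under
$G=\prod\PGL(T_{z_i}X_i)$.

\begin{prop}\label{frame}
For $z$ as in Proposition \ref{zar}, the set $\{(gz,[dg_z])\mid g\in\Gamma\}$ is Zariski dense in
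$\mca{P}$.
\end{prop}
\begin{proof}
The argument is an algebraic version of the computation of the algebraic hull of a cocycle. The
group $\Gamma$ acts on $\mca{P}$, commuting with $G$, and our set is the orbit of $(z,1)$. Let
$Q$ be its Zariski closure and put $H=\{a\in G\mid Qa=Q\}$. If $(z,a)\in Q$, then $Qa\subset Q$
and hence $Qa=Q$. So the fiber $Q_y$ is a single $H$-orbit for every $y$ in the Zariski dense set
$\Gamma z$. It is enough to prove $H=G$.

A subgroup of a product of perfect groups which maps onto each factor and each pair of factors
is the whole product (cf.\ \cite{ribet}). So if $H\neq G$, Goursat's lemma leaves two cases.
\begin{itemize}
\item[(a)] The image of $H$ in some factor $\PGL(T_{z_i}X_i)$ is a proper subgroup.
\item[(b)] For some $i\neq j$, the image of $H$ in the $i$-th and $j$-th factors is the graph of
conjugation by an isomorphism $a:\bb{P}(T_{z_i}X_i)\to\bb{P}(T_{z_j}X_j)$.
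\end{itemize}

Let $k$ be a conjugate of $h$ or $h'$. Call $y\in Y$ {\em resonant} for $k$ if each $y_l$ lies on
a smooth fiber at which $\beta$ is rational and has rank $2$. By Lemma \ref{betti} these points
are dense. A power of $k$ fixes such a point and acts on each $\bb{P}(T_{y_l}X_l)$ as a
nontrivial unipotent map, whose only periodic point is $L_k(y_l)$.

\medskip
In case (a), the image of $H$ is a proper algebraic subgroup of $\PGL_2$, so it preserves a
nonempty finite set $\Sigma\subset\bb{P}(T_{z_i}X_i)$. The sets
$\Sigma(y)=\bigcup_{q\in Q_y}q_i(\Sigma)$ form a constructible, equivariant family. They are
finite and nonempty on $\Gamma z$, hence on a dense Zariski open set. At the resonant points of
this open set we get $\Sigma(y)=\{L_k(y_i)\}$. So this equality holds for general $y$. Taking
$k=h$ and $k=h'$, we find that the two fibrations coincide, a contradiction.

\medskip
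In case (b), the map $\Phi(y)=q_j\,a\,q_i^{-1}$ is independent of $q\in Q_y$ for $y\in\Gamma z$,
hence for general $y$. It is an equivariant rational family of isomorphisms
$\bb{P}(T_{y_i}X_i)\to\bb{P}(T_{y_j}X_j)$. Using resonant points again, we obtain
\[\Phi(y)\,L_k(y_i)=L_k(y_j)\]
for general $y$ and for each of the countably many $k$. Fix very general values of all
coordinates except $y_i$. Then $\Phi$ trivializes $\bb{P}(TX_i)$ over a Zariski open set, and all
the direction fields $L_k$ become constant. Therefore the curves along which some two different
fields $L_k$ are tangent are finite in number. They are permuted by $\Gamma$, so they are
periodic.

By Lemma \ref{degree} the fibrations $f_h$, $f_{h'}$, $f_{h'}\circ h$ are distinct. On the
complement $V$ of a finite set in $U_i$, they define pairwise transverse line subbundles
$L_1,L_2,L_3$ of the tangent bundle. Then $TV=L_1\oplus L_2$ and $L_1\simeq L_3\simeq L_2$, so
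$L_1^{\otimes2}$ is trivial. Since $V$ is simply connected, $L_1$ is trivial.

Contracting a generator of $L_1$ with $\omega_i$, we get a nonzero regular $1$-form on $V$ which
vanishes on the fibers of $f_h$. A general fiber is a compact curve in $V$, so this form is
$f_h^*\eta$ for a rational form $\eta$ on $\bb{P}^1$. But $\eta$ has a pole, and $f_h^*\eta$ has
a pole along every component of the corresponding fiber. By Lemma \ref{per} (1) one of these
components meets $V$. This is a contradiction.
\end{proof}

\section{Invariant tori in a special submanifold}\label{tori}

{\textbf{The reduction.}}
Fix $z\in U_1\times\dots\times U_n$ and put $M=M_z$. Discard the periodic coordinates of $z$, and
keep one coordinate from each class of those related by links. By Lemma \ref{links}, after
renumbering, this identifies $M$ with
\[S_1\times\dots\times S_m\subset U_1\times\dots\times U_m .\]
Here either $S_i=U_i$, or $S_i$ is a component of $\Fix(c_i)\cap U_i$ for an antiholomorphic
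involution $c_i$ which is a link. We put $\bb{K}_i=\bb{C}$ in the first case and
$\bb{K}_i=\bb{R}$ in the second, and we write $\dim_{\bb{R}}M=2d$.

The {\em natural measure} $\mu_M$ is the product of the measures
$\omega_i\wedge\overline{\omega_i}$ on the factors of the first kind and $|\omega_i|$ on those of
the second kind. It is finite and has a smooth positive density.

The sets $\Fix(c_i)\cap U_i$ are semialgebraic and have finitely many components. So, passing to
finite index, we assume that $\Gamma$ fixes the periodic coordinates, commutes with all links
between the $X_i$ and preserves each $S_i$. Then it preserves $\mu_M$.

Let $M^\circ$ be the set of points of $M$ which satisfy no equation (\ref{eqs}) other than those
satisfied by $z$. It is invariant and contains $z$.

\begin{lem}\label{conn}
The set $M\setminus M^\circ$ is a countable union of closed analytic subsets of real codimension
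at least $2$. In particular $M^\circ$ is dense and connected.
\end{lem}
\begin{proof}
There are countably many equations by Lemmas \ref{per} and \ref{links}. An equation $x_j=p$, or
$x_j=c(x_i)$ with $i\neq j$, determines $x_j$, and $\dim S_j\ge2$. A new equation $x_i=c(x_i)$
either forces $x_i$ to be periodic, or defines a real surface in $S_i=U_i$.
\end{proof}

\medskip
{\textbf{Fiber directions.}}
Let $\mca{K}$ be the set of conjugates of $h$ in $\Gamma$. For $k\in\mca{K}$ we also write $f_k$
for the product of the $m$ fibrations. Let $M_k\subset M$ be the open set where all coordinates
lie on smooth fibers. For $w\in M_k$ put
\[A_k(w)=T_wM\cap\ker df_k=\bigoplus_iA_{k,i}(w).\]
Each $A_{k,i}(w)$ is a $\bb{K}_i$-line in $T_{w_i}S_i$. Indeed, in the real case $c_i$ commutes
with $k$. So it preserves $L_k(w_i)$, and $f_k(S_i)$ lies in the fixed circle of the induced
involution of $\bb{P}^1$. Thus $\dim_{\bb{R}}A_k(w)=d$, and $f_k$ is locally a submersion of
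$M_k$ onto a $d$-dimensional product of discs and arcs.

We say that $k$ is {\em good at $w$} if $w\in M_k$ and no coordinate $w_i$ is $k$-periodic.

\begin{lem}\label{dir}
Let $w\in M^\circ$. The tuples $(A_{k,i}(w))_i$, for $k$ good at $w$, are contained in no proper
real algebraic subset of $R=\prod_i\bb{P}_{\bb{K}_i}(T_{w_i}S_i)$.
\end{lem}
\begin{proof}
Let $Y$ be the product of all $X_i$, $i\le m$, and of the $X_i^c$ with $S_i=U_i$. Let
$\hat w\in Y$ have the coordinate $w_i$ in both $X_i$ and $X_i^c$. Since $w\in M^\circ$, this
point satisfies the assumption of Proposition \ref{zar}. The product $R_{\bb{C}}$ of the
projectivized tangent spaces at its coordinates is the complexification of $R$.

By Proposition \ref{frame} the pairs $\bigl(g\hat w,\ (dg)^{-1}L_h(g\hat w)\bigr)$ are Zariski
dense in $Y\times R_{\bb{C}}$. The second entry is the tuple of fiber directions of $k=g^{-1}hg$
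at $\hat w$. By Lemma \ref{per} (3), if $k$ is not good at $w$, then $g\hat w$ lies in a fixed
proper Zariski closed subset of $Y$. So the remaining pairs are still Zariski dense.
\end{proof}

\medskip
{\textbf{The tori.}}
Near the fiber through $w\in M_k$, take the product of the Betti coordinates. Then
$k(t,y)=(t,y+\beta(t))$ with $y\in\bb{R}^{2m}/\bb{Z}^{2m}$. A {\em relation} of $k$ at $w$ is an
integral linear form $\ell$ on $\bb{R}^{2m}$ such that $\ell(\beta(f_k(w)))\in\bb{Q}$. Let
$V_k(w)\subset\bb{R}^{2m}$ be the common kernel of the relations.

By Kronecker's theorem, the closure of the $k$-orbit of $w$ is a finite union of translates of
the subtorus with Lie algebra $V_k(w)$. The map $k$ is minimal on it, and the only invariant
probability measure is the Haar measure $\mu_{k,w}$. Smooth fibers lie in the $U_i$ and $M$ is
closed in $\prod U_i$, so this orbit closure lies in $M$. Regarding $V_k(w)$ as a space of
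tangent vectors, we have
\[V_k(w)\subset A_k(w).\]
If $k$ is good at $w$, then $V_k(w)$ has nonzero projection to every $A_{k,i}(w)$.

Let $W\subset M$ be a submanifold. A point $w\in W$ is {\em typical} in $W$ if, for every
$k\in\mca{K}$ with $w\in M_k$ and every relation $\ell$ of $k$ at $w$, the function
$\ell\circ\beta\circ f_k$ is constant near $w$ on $W$. The other points lie in a countable union
of nowhere dense analytic subsets of open sets of $W$. In particular typical points are dense.

\begin{lem}\label{typ}
Let $W'\subset W\cap M_k$ be a connected open set lying in one Betti chart.
\begin{enumerate}
\item The space $V_k(w)\subset\bb{R}^{2m}$ is the same for all typical $w\in W'$.
\item If $f_k|_W$ has rank $d$ at some point of $W'$, then $V_k(w)=A_k(w)$ for all typical
$w\in W'$.
\end{enumerate}
\end{lem}
\begin{proof}
By analyticity, the relations at a typical point are exactly the forms $\ell$ for which
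$\ell\circ\beta\circ f_k$ is a rational constant on $W'$. This gives (1). It also shows that the
common space contains the image of the differential of $\beta\circ f_k$ at every point of $W'$.
In case (2), $f_k(W')$ contains a $d$-dimensional product of discs and arcs, on which $\beta$ has
generic rank $d$ by Lemma \ref{betti}. Hence $\dim V_k(w)\ge d=\dim A_k(w)$.
\end{proof}

The following proposition is the main point of the paper.

\begin{prop}\label{key}
Let $W\subset M$ be a submanifold and let $w\in W\cap M^\circ$ be typical in $W$. Assume that
$V_k(w)\subset T_wW$ for every $k\in\mca{K}$ with $w\in M_k$. Then $W$ is open in $M$.
\end{prop}
\begin{proof}
Put $T=T_wW$. A tuple of nonzero $\bb{K}_i$-linear forms $\lambda_i:T_{w_i}S_i\to\bb{K}_i$
defines a real linear map
\[\lambda:T\to\bigoplus_i\bb{K}_i,\qquad v\mapsto(\lambda_i(v_i))_i .\]
Its rank depends only on the point $(\ker\lambda_i)_i\in R$, and it is maximal outside a proper
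real algebraic subset. By Lemma \ref{dir} we can choose $\lambda$ of maximal rank with
$\ker\lambda_i=A_{k,i}(w)$, where $k$ is good at $w$.

We claim that $\lambda$ is surjective. Otherwise a real linear form $\phi=\sum\phi_i$ on
$\bigoplus\bb{K}_i$ vanishes on the image, with $\phi_j\neq0$ for some $j$. Since $k$ is good,
there is $v\in V_k(w)\subset\ker\lambda$ with $v_j\neq0$. Choose a $\bb{K}_j$-linear form $\xi$
on $T_{w_j}S_j$ with $\phi_j(\xi(v_j))\neq0$, and replace $\lambda_j$ by
$\lambda_j+\varepsilon\xi$. The perturbation sends $v\in\ker\lambda$ outside the image of
$\lambda$. So the rank increases for small $\varepsilon\neq0$, a contradiction.

Thus $f_k|_W$ has rank $d$ at $w$. Lemma \ref{typ} gives $A_k(w)=V_k(w)\subset T$. Both the
kernel and the image of $df_k|_T$ now have dimension $d$, so $\dim T=2d$.
\end{proof}

\begin{lem}\label{fields}
Each $w\in M^\circ$ has a neighborhood $O$ in $M$ with analytic vector fields
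$\xi_1,\dots,\xi_{2d}$ which span the tangent spaces and have the following property. For each
$a$ there is $k\in\mca{K}$ such that $O\subset M_k$, the field $\xi_a$ is constant in the Betti
coordinates of $k$, and $\xi_a(w')\in V_k(w')$ for every $w'\in O$ which is typical in $M$.
\end{lem}
\begin{proof}
Applying Lemma \ref{dir} twice, we find $k,k'$ good at $w$ with $A_{k,i}(w)\neq A_{k',i}(w)$ for
all $i$. Then $T_wM=A_k(w)\oplus A_{k'}(w)$. By Lemma \ref{typ} for $W=M$, near $w$ the space
$A_k$ equals $V_k$ at typical points and is constant in Betti coordinates. The same holds for
$k'$. Take constant bases of these two spaces.
\end{proof}

\section{Orbit closures and invariant measures}\label{proofs}

We keep the notation of Section \ref{tori}.

\begin{prop}\label{top}
The orbit of $z$ is dense in $M$.
\end{prop}
\begin{proof}
Let $Z$ be its closure in $M$. Among the submanifolds contained in $Z$ which meet $M^\circ$, let
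$W$ be one of maximal dimension. There is at least one, namely $\{z\}$. By Lemma \ref{conn} and
Baire's theorem, some $w\in W\cap M^\circ$ is typical in $W$.

Let $k\in\mca{K}$ satisfy $w\in M_k$, and let $v\in V_k(w)$. By Lemma \ref{typ} (1) we have
$w'+sv\in Z$, in Betti coordinates, for all $s\in\bb{R}$ and all typical $w'\in W$ near $w$. As
$Z$ is closed, this holds for all $w'\in W$ near $w$. If $v\notin T_wW$, these points give a
submanifold of $Z$ through $w$ of larger dimension. Hence $V_k(w)\subset T_wW$, and $W$ is open
by Proposition \ref{key}. So the interior $Z'$ of $Z$ is nonempty.

Now let $w\in M^\circ$ be any point in the closure of $Z'$, and take the vector fields of Lemma
\ref{fields}. Their local flows move each typical point of $M$ inside the closure of its orbit.
Typical points are dense, so the flows send open subsets of $Z$ into $Z$, and therefore preserve
$Z'$. Compositions of these flows connect $w$ with every nearby point. Hence $w\in Z'$.

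Thus $Z'\cap M^\circ$ is nonempty, open and closed in $M^\circ$. Lemma \ref{conn} gives $Z=M$.
\end{proof}

\begin{prop}\label{meas}
A finite invariant measure $\nu$ carried by $M^\circ$ is a multiple of $\mu_M$.
\end{prop}
\begin{proof}
Assume $\nu\neq0$. For $k\in\mca{K}$, the ergodic decomposition with respect to $k$ reads
\begin{equation}\label{erg}
\nu|_{M_k}=\int_{M_k}\mu_{k,w}\,d\nu(w).
\end{equation}
Among the submanifolds $W\subset M$ with $\nu(W)>0$, take one of minimal dimension. A nowhere
dense analytic subset of an open set of $W$ is a countable union of submanifolds of smaller
dimension, so it has measure zero. Thus almost every point of $W$ is typical in $W$ and lies in
$M^\circ$.

Let $O$ belong to a countable basis of open sets, and put
\[B=\{w\in W\cap O\cap M_k\mid\mu_{k,w}(W\cap O)=0\}.\]
The measure $\mu_{k,w}$ depends only on the closure of the $k$-orbit of $w$. So
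$\mu_{k,w}(B)=0$ for all $w$, and $\nu(B)=0$ by (\ref{erg}). Hence for almost every
$w\in W\cap M_k$, every neighborhood of $w$ in $W$ has positive $\mu_{k,w}$-measure. The local
analytic equations of $W$ then vanish on the torus near $w$, that is, $V_k(w)\subset T_wW$.
Since $\mca{K}$ is countable, Proposition \ref{key} shows that $W$ is open.

By minimality, $\nu$ vanishes on all submanifolds of positive codimension. So $\nu$-almost every
point is typical in $M$. Take $O$ and $\xi_a$ as in Lemma \ref{fields}. For the corresponding $k$
and almost every $w$, the field $\xi_a$ is an infinitesimal translation tangent to the support of
$\mu_{k,w}$. Hence (\ref{erg}) gives
\[\int\xi_a\varphi\,d\nu=0\qquad\text{for all }\varphi\in C_c^\infty(O).\]
The same holds for $\mu_M$. Write $\nu=u\,\mu_M$ on $O$, with $u$ a distribution. Then
$\xi_au=0$ for all $a$, so $u$ is locally constant. As $M^\circ$ is connected and has full
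measure for both $\nu$ and $\mu_M$, the proposition follows.
\end{proof}

\noindent{\textbf{Proof of Theorem \ref{thm2}:}}
By Proposition \ref{top}, $M_z$ is the closure of the orbit of $z$ under a subgroup of finite
index. This gives (1). The sets $M_z^\circ$ form a countable partition of $\prod U_i$, and
$\Gamma$ permutes them with finite orbits. We obtain (2) by applying Proposition \ref{meas} to
the restriction of the measure to each of them. \qed

\medskip
\noindent{\textbf{Proof of Corollary \ref{cor1}:}}
As in Lemma \ref{per} (1), the periodic curves are $(-2)$-curves forming a negative definite
configuration. They contract to rational double points of a projective surface $S_0$. By
Campana's theorem \cite{campana}, either $\pi_1(S^\circ)$ is finite or $S_0$ has a finite cover
by a torus, \'etale in codimension one. (For an Enriques surface, apply it to the $K3$ cover.)

So the universal cover of $S^\circ$ extends to a finite cover $X_0\to S_0$. The minimal
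resolution $X$ of $X_0$ is a $K3$ surface. The lifts of the elements of $G$ form a group
$\Gamma\subset\Aut(X)$, and a power of a lift of a twist is a twist. The periodic curves of $X$
are exactly the exceptional curves over $X_0$. Thus $U$ is the smooth locus of $X_0$, which is
the universal cover of $S^\circ$ together with a finite invariant set. Hence $X$ is a
$\Gamma$-surface. Orbit closures and invariant measures on $(S^\circ)^n$ lift along the finite
covering. \qed

\medskip
\noindent{\textbf{Proof of Corollary \ref{cor2}:}}
By Proposition \ref{meas}, $\vol$ is ergodic. Its image on the graph of the map is an ergodic
measure on $U_1\times U_2$ whose two marginals are the volumes. By Theorem \ref{thm2} it is the
product measure or is equidistributed on the graphs of finitely many links. Since it is carried
by the graph of a map, it is carried by the graph of one link. \qed

\section{Elliptic fibrations on a Jacobian Kummer surface}\label{kummer}

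Let $C$ be the curve $y^2=\prod_{i=1}^6(s-a_i)$ and $X$ its Jacobian Kummer surface. We put
$\Gamma=\Aut(X)$ and make no generality assumption in this section. We use the notation of
\cite[Section 4]{ohashi}. Thus $H$ is the hyperplane class of the Kummer quartic, the $N_\alpha$
($\alpha=0$ or $ij$) are the sixteen exceptional curves, and $T_1,\dots,T_6$ are the tropes which
meet $N_0$, so that
\[H\sim2T_i+N_0+\sum_{j\neq i}N_{ij}.\]
Translations by $2$-torsion points and switches permute the sixteen exceptional curves and the
sixteen tropes transitively.

\medskip
{\textbf{The double plane.}}
Regard $\bb{P}^2$ as the space of polynomials $q(s)$ of degree at most $2$. Projection from the
node corresponding to $N_0$ is given by $|H-N_0|$. It presents $X$ as the minimal resolution of
\[y^2=\prod_{i=1}^6q(a_i).\]
The branch lines $l_i=\{q(a_i)=0\}$ are the images of the $T_i$. The only contracted curves are
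the $N_{ij}$, which lie over the points $p_{ij}=l_i\cap l_j$. The curve $N_0$ maps isomorphically
onto the conic $Q$ of squares, whose tangents are the lines $\{q(a)=0\}$. The point $N_0\cap T_i$
corresponds to $(s-a_i)^2$.

The pencil of lines through $p_{ij}$ gives a well known elliptic fibration (see \cite{kumar})
\[f_{ij}=q(a_i)/q(a_j):X\to\bb{P}^1,\]
with fiber class $H-N_0-N_{ij}$. Its fiber over $0$ is $2T_i+\sum_{k\neq i,j}N_{ik}$, of type
$\mathrm{I}_0^*$. The curves $T_k$, $k\neq i,j$, are sections.

We compute for $f_{12}$. Write $q=(s-a_1)^2-\lambda(s-a_1)(s-a_2)+t(s-a_2)^2$, so that
$t=f_{12}$. For $k=3,\dots,6$ put
\[b_k=\frac{a_k-a_1}{a_k-a_2},\qquad\lambda_k=b_k+\frac{t}{b_k}.\]
After rescaling $y$, the surface is $y^2=t\prod_{k=3}^6(\lambda-\lambda_k)$. We use the cross
ratio
\[[x_3,x_4,x_5,x_6]=\frac{(x_6-x_4)(x_5-x_3)}{(x_6-x_3)(x_5-x_4)}.\]
Put $\rho=[a_3,\dots,a_6]=[b_3,\dots,b_6]$ and $\Lambda=[\lambda_3,\dots,\lambda_6]$. From
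$\lambda_k-\lambda_l=(b_l-b_k)(t-b_kb_l)/b_kb_l$ we get
\begin{equation}\label{lam}
\Lambda=\rho\,\frac uv,\qquad u=(t-b_4b_6)(t-b_3b_5),\quad v=(t-b_3b_6)(t-b_4b_5).
\end{equation}
Note that $u-v=(b_3-b_4)(b_6-b_5)\,t$. In the coordinate
$x=[\lambda_3,\lambda_4,\lambda_5,\lambda]$, after absorbing squares into $y$, the surface
becomes
\begin{equation}\label{leg}
y^2=t\,v\cdot x(x-1)(x-\Lambda).
\end{equation}
At $x=\rho$ the right-hand side is a nonzero constant times $t^2$. So there is a section $R$ with
$x=\rho$. Let $h_{12}\in\Aut(X)$ be the translation by $R$, and define all $h_{ij}$ in the same
way.

\begin{lem}\label{add}
The automorphism $h_{ij}$ is a twist. It has no periodic point on $N_{ik}\setminus T_i$ for
$k\neq i,j$.
\end{lem}
\begin{proof}
Take $ij=12$. The section $R$ and the $2$-torsion section $x=\Lambda$ both pass through the node
$(t,x)=(0,\rho)$ of (\ref{leg}). Since $\Lambda-\rho$ has a simple zero at $t=0$, they meet its
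exceptional curve at different points. So their difference specializes to a nonzero element of
the identity component $\bb{G}_a$ of the group of smooth points of the $\mathrm{I}_0^*$ fiber.
Hence $R$ has infinite order in this group.
\end{proof}

\begin{prop}\label{kum}
The surface $X$ has no periodic curves, so it is a $\Gamma$-surface with $U=X$. If the $a_i$ do
not lie on a circle, the identity is the only link $X\to X$.
\end{prop}
\begin{proof}
A periodic curve is contracted by every $f_{ij}$. No line passes through all the $p_{ij}$, so its
image in $\bb{P}^2$ is a point. Then it is some $N_{ij}$, but this curve is not contracted by
$f_{ij}$.

Let $c$ be a link. Taking images of curves, it acts on the N\'eron--Severi lattice as an
isometry, and it fixes the fiber class of every twist. Conjugating the $h_{ij}$ by translations,
we see that it fixes $H-N_\alpha-N_{\alpha'}$ for all $\alpha\neq\alpha'$. So it fixes
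$N_\alpha-N_{\alpha'}$. Then $c(N_\alpha)\cdot(N_\alpha-N_{\alpha'})=-2$, which forces
$c(N_\alpha)=N_\alpha$. Hence $c$ also fixes $H$ and preserves each $T_i$.

If $c$ is holomorphic, it acts on $\bb{P}^2$ preserving six lines in general position, hence
trivially. The covering involution does not preserve $N_0$, so $c$ is the identity. If $c$ is
antiholomorphic, it acts on $N_0\simeq\bb{P}^1$ fixing the six points $a_i$. These points then
lie on a circle.
\end{proof}

{\rmk} Suppose that the $a_i$ are real and that $X$ has Picard number $17$. Complex conjugation
preserves $H$ and all $N_\alpha$. Its commutator with any automorphism acts trivially on the
N\'eron--Severi lattice, and is the identity by the argument above. So it is a link, and the
assumption on the branch points in Theorem \ref{thm1} cannot be dropped. Theorem \ref{thm2}
shows that, apart from periodic points, the only constraints on distinct points are then to be
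real or to be conjugate to one another.

\section{Periodic points}\label{periodic}

\begin{prop}\label{none}
Assume that $a_4,a_5,a_6\in\bb{Q}$ and that $a_1,a_2,a_3$ are algebraically independent over
$\bb{Q}$. Then $\Aut(X)$ has no periodic point.
\end{prop}
\begin{proof}
First we exclude the singular fibers. By Lemma \ref{add} for $h_{12}$ and $h_{32}$, a periodic
point on $N_{13}$ would lie on both $T_1$ and $T_3$, which are disjoint. So there is no periodic
point on any curve in the orbit of $N_{13}$. This covers the fibers of $f_{12}$ over $0$ and
$\infty$.

The other singular fibers lie over the six distinct values $b_kb_l$. Such a fiber consists of
$N_{kl}$ and one further curve. The section $T_k$ meets $N_{kl}$, and a section $T_r$ with
$r\neq1,2,k,l$ meets the other component. The translation taking $T_k$ to $T_r$ shows that this
component is also in the orbit of $N_{13}$. The same applies to $f_{23}$ and $f_{31}$.

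\medskip
Suppose that $w$ is periodic, and let $t_{12},t_{23},t_{31}$ be the values of the three
fibrations at $w$. They are regular values and
\begin{equation}\label{prod}
t_{12}\,t_{23}\,t_{31}=1 .
\end{equation}
Let $k_i\subset\bb{C}$ be the algebraic closure of $\bb{Q}(a_i)$, and let $L=k_1k_2k_3$.

The twist $h_{12}$ has finite order on the fiber through $w$. So the point with $x=\rho$ is
torsion on the Legendre curve with parameter $\Lambda_0=\Lambda(t_{12})$. This is a polynomial
equation for $\Lambda_0$ over $\bb{Q}(\rho)=\bb{Q}(a_3)$, and it is nontrivial because $R$ has
infinite order. Hence $\Lambda_0\in k_3$. Also $\Lambda_0\neq0,1,\infty$ since the fiber is
smooth, and $\Lambda_0\neq\rho$ since $t_{12}\neq0,\infty$.

By (\ref{lam}), $t_{12}$ is a root of the quadratic polynomial
\begin{equation}\label{quad}
\rho\,u(t)-\Lambda_0\,v(t)\in k_3(a_1,a_2)[t].
\end{equation}
Let $t'_{12}$ be the other root. Then
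\begin{equation}\label{norm}
t_{12}\,t_{12}'=\prod_{k\neq1,2}\frac{a_k-a_1}{a_k-a_2},\qquad t_{12}+t_{12}'\neq0 .
\end{equation}
For the inequality, regard the sum as a rational function of the indeterminates $a_1,a_2$ over
$k_3$. It takes the value $2$ at $a_1=a_2$.

We claim that (\ref{quad}) is irreducible over $L$. By the dual form of Steiner's theorem, the
lines which cut $l_3,\dots,l_6$ with cross ratio $\Lambda_0$ envelop a smooth conic $Q_0$ defined
over $k_3$. It differs from $Q$, whose tangents have cross ratio $\rho$. The roots of
(\ref{quad}) correspond to the two tangents from $p_{12}$ to $Q_0$. So, up to a square, the
discriminant is the value at $p_{12}$ of an equation of $Q_0$.

The map $(a_1,a_2)\mapsto p_{12}=(s-a_1)(s-a_2)$ is the double cover
$\bb{P}^1\times\bb{P}^1\to\bb{P}^2$ branched along $Q$, and it maps the curves
$a_i=\mathrm{const}$ to lines. Hence the discriminant has odd order along a curve which is not of
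the form $a_i=\mathrm{const}$. The extension $L/k_3(a_1,a_2)$ is unramified along such a curve.
This proves the claim.

\medskip
The same conclusions hold for $t_{23}$ and $t_{31}$. Put $r_{ij}=t'_{ij}/t_{ij}$. By
irreducibility and (\ref{norm}), $r_{ij}\neq\pm1$. When we multiply the three products in
(\ref{norm}), the factors with $k=4,5,6$ cancel. With (\ref{prod}) this gives
\[r_{12}\,r_{23}\,r_{31}
=\frac{a_3-a_1}{a_3-a_2}\cdot\frac{a_1-a_2}{a_1-a_3}\cdot\frac{a_2-a_3}{a_2-a_1}=-1 .\]

An element of the Galois group of $L(t_{12},t_{23},t_{31})/L$ replaces $t_{ij}$ by $t'_{ij}$ for
$ij$ in some subset $J$ of the three indices. By (\ref{prod}), $\prod_{ij\in J}r_{ij}=1$. So
$\#J=2$ for every nontrivial element. Each $t_{ij}$ is moved by some element. Hence two different
subsets $J$ occur, and their composition gives the third. It follows that
\[r_{12}r_{23}=r_{23}r_{31}=r_{31}r_{12}=1 .\]
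Then $r_{12}^2=1$, a contradiction.
\end{proof}

\noindent{\textbf{Proof of Theorem \ref{thm1}:}}
A group of automorphisms of a $K3$ surface which contains a twist and preserves no curve has
finitely many periodic points \cite[Theorem C]{cd-fin}. So $P$ is finite by Lemma \ref{add} and
Proposition \ref{kum}. By the same proposition, a tuple $z$ of distinct points of $X\setminus P$
satisfies no nontrivial equation (\ref{eqs}). Thus $M_z=X^n$, and $M_z^\circ$ is the set of all
such tuples. Propositions \ref{top} and \ref{meas} give (1) and (2). In case (3), we move three
branch points to rational numbers and apply Proposition \ref{none}. \qed

\end{document}
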